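# Littlewood–Richardson coefficients near the Plancherel limit shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $c^\lambda_{\mu\nu}$ be a Littlewood–Richardson coefficient with $|\lambda|=n$, $|\mu|=k$, $|\nu|=n-k$, where $k/n$ stays away from $0$ and $1$. We find its asymptotics for all triples of diagrams sufficiently close to the Plancherel limit shape. The answer is a product of Mehler kernels in the coordinates of Kerov's central limit theorem. It follows that a Plancherel random triple has a positive coefficient with probability tending to $1$. We also express the largest coefficient, up to a factor $\exp O(\log^2n)$, through the largest dimensions of irreducible representations. The previous bounds in this problem of Stanley differed by a factor $\exp O(\sqrt n)$.

**Contents**

- §0. Introduction
- §1. The polynomials $F_\lambda$ and an exact formula
- §2. Stable diagrams
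- §3. A Gaussian bound for $F_\lambda$
- §4. Cumulants and the local form of $F_\lambda$
- §5. The asymptotic formula
- §6. Random triples and the largest coefficient
- §7. Discussion
- References

## §0. Introduction

**Main result.** Write $\mathbb Y_n$ for the set of Young diagrams with $n$ boxes, $\chi^\lambda$ for the irreducible characters of $\mathfrak S_n$, and $M_n(\lambda)=\dim^2\lambda/n!$ for the Plancherel measure. Fix $\theta_0\in(0,\frac12)$. Throughout,
$$\lambda\in\mathbb Y_n,\quad \mu\in\mathbb Y_k,\quad \nu\in\mathbb Y_l,\qquad k+l=n,\qquad \theta:=k/n\in[\theta_0,1-\theta_0].$$
We normalize the Littlewood–Richardson coefficient by
$$c^\lambda_{\mu\nu}=\frac{\dim\lambda\,\dim\mu\,\dim\nu}{k!\,l!}\;W=\binom nk^{1/2}\big(M_n(\lambda)M_k(\mu)M_l(\nu)\big)^{1/2}\,W. \tag{0.1}$$

Kerov's coordinates of $\lambda$ are the numbers
$$\eta_j(\lambda)=\frac{n^{\downarrow j}}{\sqrt{j\,n^j}}\,\frac{\chi^\lambda_{(j,1^{n-j})}}{\dim\lambda},\qquad j\ge2,$$
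where $n^{\downarrow j}=n(n-1)\cdots(n-j+1)$ and $\eta_j=0$ for $j>n$. Put
$$\eta_j=\eta_j(\lambda),\qquad \zeta_j=\theta^{j/2}\eta_j(\mu)+(1-\theta)^{j/2}\eta_j(\nu),\qquad \Theta_j=\theta^j+(1-\theta)^j,$$
$$\mathcal M=\prod_{j\ge2}\frac1{\sqrt{1-\Theta_j}}\exp\left(\frac{\eta_j^2}2-\frac{(\eta_j-\zeta_j)^2}{2(1-\Theta_j)}\right). \tag{0.2}$$

Our main result (Theorem 5.1) is that
$$W=\mathcal M\cdot\exp O\!\left(B^3n^{-1/2}\log^2n\right) \tag{0.3}$$
whenever the three diagrams are *$B$-stable*, with $\log n\le B\le n^{1/4-\epsilon}$. Stability means that adding or removing one rim hook cannot increase the Poissonized Plancherel weight by more than a factor $e^{2B}$.

**Three consequences.**

(a) *All triples near the limit shape.* Suppose that the three profiles lie within $n^{1/4-\epsilon}$ of their limit shapes, and that the first rows and columns are not too long. Then $c^\lambda_{\mu\nu}>0$. If the distance is at most $n^{1/6-\epsilon}$, then $W\sim\mathcal M$ (Corollary 5.3).

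(b) *Random triples.* For independent Plancherel diagrams, $c^\lambda_{\mu\nu}>0$ with probability at least $1-\exp(-n^{1/4-\epsilon})$, and $W$ has an explicit limit law (Theorem 6.1).

(c) *The largest coefficient.* Let $D_n$ be the largest value of $\dim\lambda$ on $\mathbb Y_n$. Let $\mathbf c(n,k)$ be the largest $c^\lambda_{\mu\nu}$ with the above sizes, and $\mathbf c(n)=\max_k\mathbf c(n,k)$. Then (Theorem 6.2)
$$\mathbf c(n,k)=\frac{D_nD_kD_l}{k!\,l!}\,e^{O(\log^2n)},\qquad \mathbf c(n)=2^{n/2}e^{-\Theta(\sqrt n)}. \tag{0.4}$$
Any three diagrams of maximal dimension attain $\mathbf c(n,k)$ with this accuracy.

**History of the problem.** Stanley [St] showed that $\log_2\mathbf c(n)\sim n/2$ and asked which triples give the largest coefficients. Pak, Panova and Yeliussizov [PPY] proved that
$$\binom nk^{1/2}e^{-O(\sqrt n)}\le\mathbf c(n,k)\le\binom nk^{1/2},$$
and that extremal triples have the limit shape of Logan–Shepp and Vershik–Kerov. They also showed that two diagrams of nearly maximal dimension can be completed to a triple with a large coefficient. Their lower bounds come from averaging, so they do not apply to a prescribed triple.

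Other results concern sums of coefficients or a coarser scale. Harris and Willenbring [HW] computed the sum of squares. Biane [Bi] and Śniady [Śn] proved a law of large numbers and a central limit theorem for a random component of an outer product. Large deviations were studied in [BGH], and for continuous hives in [NS]. We know of no earlier asymptotic formula for an individual coefficient in the present regime.

**Links with Kerov's central limit theorem.** Kerov's theorem [Ke] says that the $\eta_j$ become independent standard Gaussians under $M_n$. Our starting idea is taken from its proof by Ivanov and Olshanski [IO]. They expand observables in the basis of normalized characters and filter this basis so that each lower step costs a factor $n^{-1/2}$. The top terms are products of Hermite polynomials in the $\eta_j$ [IO, Proposition 6.3].

If we insert these top terms into the character formula for $W$, Mehler's formula sums the series to (0.2). The difficulty is to justify this for a fixed triple. The sum can be as small as $e^{-CB^2}$ while its terms are as large as $e^{CB^2}$.

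**Techniques.** We collect all character values of $\lambda$ in one polynomial $F_\lambda$ and write $W$ as a Gaussian integral of three such polynomials. Two estimates are then needed.

The first is a global bound for $F_\lambda$, obtained from free fermions. General character bounds ([RŚ], [FŚ], [Te]) do not replace it, because near the limit shape they lose a factor $\sqrt n$ on each short cycle.

The second is a version of the Hermite approximation that is uniform up to degree of order $\sqrt n$. It comes from the contour formula of Rattan and Śniady [RŚ] and the usual tree bound for sums over connected graphs. The Schwarz lemma joins the two estimates.

**Organization of the paper.** In §1 we derive the exact formula. In §2 we exhibit three classes of stable diagrams. The two estimates are proved in §§3–4, formula (0.3) in §5, and consequences (b) and (c) in §6. In §7 we comment on the scope of the results.

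The number $\epsilon\in(0,\frac14)$ is fixed, and $n$ is assumed large. The letters $C,c$ denote positive constants. They may depend on $\epsilon$, $\theta_0$ and the fixed parameters of a statement, but not on $n$, $B$ or the diagrams.

## §1. The polynomials $F_\lambda$ and an exact formula

We use the notation of [Ma] and [IO]. For a partition $\rho$ of $r\le n$, set
$$p^\#_\rho(\lambda)=n^{\downarrow r}\,\chi^\lambda_{\rho\cup1^{n-r}}/\dim\lambda,$$
and set $p^\#_\rho(\lambda)=0$ if $r>n$. Let $m_j=m_j(\rho)$ be the multiplicities of the parts. Call $\rho$ *reduced* if $m_1=0$.

For a sequence $t=(t_2,t_3,\dots)$ and numbers $q>0$, $y\in\mathbb C$, put
$$\|t\|_q^2=\sum_{j\ge2}q^{2j}|t_j|^2,\qquad y\star t=(y^jt_j)_{j\ge2}.$$

**Definition 1.1.** For $\lambda\in\mathbb Y_n$ let
$$F_\lambda(t)=\sum_{\rho\ \mathrm{reduced}}\eta_\rho(\lambda)\prod_{j\ge2}\frac{t_j^{m_j}}{m_j!},\qquad \eta_\rho(\lambda)=\frac{p^\#_\rho(\lambda)}{n^{|\rho|/2}\prod_jj^{m_j/2}}.$$

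Regard the Schur function $s_\lambda$ as a polynomial in the power sums $p_1,p_2,\dots$. The Frobenius formula gives, for $\gamma>0$,
$$s_\lambda=\frac{\gamma^n\dim\lambda}{n!}\,F_\lambda(t)\quad\text{at}\quad p_1=\gamma,\quad p_j=\sqrt j\,(\gamma/\sqrt n)^jt_j\ \ (j\ge2). \tag{1.1}$$

Fix $\sigma=(\theta_0^2+(1-\theta_0)^2)^{1/8}<1$. Since $\Theta_j^{1/j}$ decreases with $j$, we have
$$\Theta_j\le\sigma^{4j},\qquad j\ge2. \tag{1.2}$$
For $x\in\mathbb C$ put
$$P_x(t)=F_\mu\Big(\tfrac{x\sqrt\theta}\sigma\star t\Big)\,F_\nu\Big(\tfrac{x\sqrt{1-\theta}}\sigma\star t\Big),\qquad Q(t)=F_\lambda(\sigma\star t).$$
Let $\mathbb E$ denote expectation over independent standard complex Gaussians $t_j$, so that $\mathbb E\,t_j^a\bar t_j^{\,b}=a!\,\delta_{ab}$.

**Proposition 1.2.** *Define the numbers $w_r$ by $I(x):=\mathbb E[P_x(t)Q(\bar t)]=\sum_{r=0}^nw_rx^r$. Then*
$$W=\sum_{r=0}^n\frac{n^r}{n^{\downarrow r}}\,w_r. \tag{1.3}$$

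*Proof.* By Frobenius reciprocity,
$$c^\lambda_{\mu\nu}=\sum_{\alpha\in\mathbb Y_k,\ \beta\in\mathbb Y_l}\frac{\chi^\lambda_{\alpha\cup\beta}\,\chi^\mu_\alpha\,\chi^\nu_\beta}{z_\alpha z_\beta}. \tag{1.4}$$
Let $\rho,\tau$ be obtained from $\alpha,\beta$ by deleting the parts equal to $1$, and let $r=|\rho|+|\tau|$. The corresponding term of $W$ is
$$\frac{p^\#_{\rho\cup\tau}(\lambda)\,p^\#_\rho(\mu)\,p^\#_\tau(\nu)}{n^{\downarrow r}z_\rho z_\tau}.$$
The Gaussian pairing produces the same term with $x^r/n^r$ in place of $1/n^{\downarrow r}$. ∎

**Proposition 1.3.** *For any triple, the terms of (1.3) with $r>r_0:=n^{4/5}$ contribute at most $\binom nk^{1/2}\exp(-cn^{4/5})$ to $c^\lambda_{\mu\nu}$, in absolute value.*

*Proof.* Column orthogonality gives $|\chi_\alpha|\le\sqrt{z_\alpha}$. Hence the square of a term of (1.4) is at most
$$\frac{z_{\alpha\cup\beta}}{z_\alpha z_\beta}=\prod_{j\ge1}\binom{m_j(\alpha)+m_j(\beta)}{m_j(\alpha)}\le\theta^{-k}(1-\theta)^{-l}\prod_{j\ge1}\Theta_j^{\,m_j(\alpha)+m_j(\beta)}\le(n+1)\binom nk\sigma^{4r}.$$
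We used the binomial theorem, $\Theta_1=1$, and (1.2). There are only $e^{O(\sqrt n)}$ terms. ∎

## §2. Stable diagrams

Encode $\lambda$ by the set of *particles* $\mathcal L(\lambda)=\{x_i=\lambda_i-i+\frac12\}$. Adding or removing a rim hook means moving one particle to a vacant site of $\mathbb Z+\frac12$. Put $\operatorname{dist}(\lambda,\pi)=|\mathcal L(\pi)\setminus\mathcal L(\lambda)|$.

For $\gamma>0$ and a diagram $\pi$ of any size, let
$$a_\gamma(\pi)=e^{-\gamma^2/2}\,\gamma^{|\pi|}\,\frac{\dim\pi}{|\pi|!}.$$
Then $a_\gamma^2$ is the Poissonized Plancherel measure, with mean size $\gamma^2$. If $\lambda$ has at most $N$ rows, then
$$\frac{\dim\lambda}{|\lambda|!}=\det\Big[\frac1{\Gamma(x_i+j+\frac12)}\Big]_{i,j=1}^N=\frac{\prod_{i<j\le N}(x_i-x_j)}{\prod_{i\le N}\Gamma(x_i+N+\frac12)}. \tag{2.1}$$

**Definition 2.1.** A diagram $\lambda\in\mathbb Y_n$ is *$B$-stable* if there is $\gamma\in[\frac12\sqrt n,2\sqrt n]$ such that
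$$a_\gamma(\pi)\le e^Ba_\gamma(\lambda)\qquad\text{whenever }\operatorname{dist}(\lambda,\pi)=1.$$

This property is preserved by transposition.

**Proposition 2.2.** *If $\lambda$ is $B$-stable and $\operatorname{dist}(\lambda,\pi)=d$, then $a_\gamma(\pi)\le d!\,e^{Bd}a_\gamma(\lambda)$.*

*Proof.* Take $N$ large. By (2.1), $a_\gamma$ is proportional to a determinant whose rows are indexed by the first $N$ particles. Express the $d$ new rows in the basis formed by the rows of $\lambda$. By Cramer's rule, each coefficient is, up to sign, the ratio of weights for a single move. The quotient $a_\gamma(\pi)/a_\gamma(\lambda)$ is the absolute value of a $d\times d$ minor of these coefficients. ∎

**Proposition 2.3.** *The diagrams in $\mathbb Y_n$ that are not $B$-stable have total Plancherel measure at most $Cn^{3/2}e^{-2B}$.*

*Proof.* Take $\gamma=\sqrt n$, so that $M_n(\lambda)\le C\sqrt n\,a_\gamma(\lambda)^2$. A diagram $\pi$ is at distance $1$ from at most $\max(n,|\pi|)$ diagrams of size $n$. Therefore
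$$\sum_{\lambda\in\mathbb Y_n}M_n(\lambda)\sum_{\operatorname{dist}(\lambda,\pi)=1}\frac{a_\gamma(\pi)^2}{a_\gamma(\lambda)^2}\le C\sqrt n\sum_\pi a_\gamma(\pi)^2\max(n,|\pi|)\le Cn^{3/2}.$$
Now apply Markov's inequality. ∎

The next proof uses a standard operation of discrete convex analysis, see [Mu].

**Proposition 2.4.** *Let $\lambda\in\mathbb Y_n$ have dimension $D_n$. There is $\gamma\in[\frac12\sqrt n,2\sqrt n]$ such that $a_\gamma(\pi)\le n^Ca_\gamma(\lambda)$ for all diagrams $\pi$. In particular, $\lambda$ is $C\log n$-stable.*

*Proof.* Consider the least concave majorant of the sequence $\log(D_m/m!)$, and take a supporting line at $m=n$. Since $D_m\le\sqrt{m!}$, this gives $\gamma>0$ and two global maximizers $\alpha,\beta$ of $a_\gamma$ with $|\alpha|\le n\le|\beta|$. It is enough to find a diagram of size $n$ whose weight is at least $n^{-C}\max a_\gamma$.

*Step 1: Reduction to a vertical strip.* By (2.1), $\log a_\gamma(\pi)$ is a sum of concave functions of the coordinates $\pi_i$ and of their differences. For an integer $b\ge0$, consider the diagrams
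$$\min(\beta,\alpha+b),\qquad\max(\alpha,\beta-b),$$
with the operations taken coordinatewise. Put $e=\beta-\alpha$. These diagrams are obtained by adding $\min(e,b)$ and $\max(e-b,0)$ to $\alpha$. This splits each $e_i$, and each $e_i-e_j$, into two summands of the same sign. By concavity, the product of the two weights does not decrease, so both new diagrams are maximizers.

Taking $b=0$, we may assume that $\alpha\subset\beta$. Letting $b$ grow, we get a chain of maximizers from $\alpha$ to $\beta$. So we may assume that $\beta/\alpha$ is a vertical strip. Let $S$ be the set of its rows.

*Step 2: Cutting the strip.* Let $\alpha^{(m)}$ be $\alpha$ together with the boxes of the strip in rows $\le m$. Call $m$ *good* if $\alpha$ together with the remaining boxes is also a diagram, say $\beta^{(m)}$. For good $m$, formula (2.1) gives
$$\frac{a_\gamma(\alpha^{(m)})\,a_\gamma(\beta^{(m)})}{a_\gamma(\alpha)\,a_\gamma(\beta)}=\prod_{i,j\in S,\ i\le m<j}\Big(1-\frac1{(x_i-x_j)^2}\Big),$$
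where the $x_i$ are the particles of $\alpha$. In every factor $\alpha_i\ge\alpha_j+1$. Hence $x_i-x_j\ge j-i+1$, and $m\le n$ if the product is nonempty. The product is therefore at least $n^{-C}$, and so $a_\gamma(\alpha^{(m)})\ge n^{-C}\max a_\gamma$.

Between two consecutive good values of $m$, only one column changes. By (2.1) and transposition, $\log a_\gamma$ is concave in the length of one column. So the same lower bound holds for all $\alpha^{(m)}$, and one of these has size $n$.

*Step 3: The size of $\gamma$.* There are $e^{O(\sqrt m)}$ diagrams of size $m$, so $\max a_\gamma\ge e^{-C(1+\gamma)}$. If $\gamma\notin[\frac12\sqrt n,2\sqrt n]$, the Poisson weight of $n$ is at most $e^{-c\max(n,\gamma^2)}$. This contradicts Step 2. ∎

Let $\lambda(u)$ be the profile of $\lambda$ and let $\Omega$ be the limit shape, as in [IO]. Let $H(z)$ be the quotient of the monic polynomials vanishing at the local minima and at the local maxima of the profile. Put
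$$\omega(z)=\tfrac12\big(z+\sqrt{z^2-4}\big),\qquad g(u)=\lambda(u)-\sqrt n\,\Omega(u/\sqrt n),$$
where $|\omega|\ge1$. The logarithmic potential of $\frac12\lambda''$ is $\log H$, and that of the arcsine law $\frac12\Omega''$ is $\log\omega$. Two integrations by parts give
$$\log\frac{H(z)}{\sqrt n\,\omega(z/\sqrt n)}=-\frac12\int\frac{g(u)\,du}{(z-u)^2}. \tag{2.2}$$

**Proposition 2.5.** *Let $1\le\Delta\le n^{1/4}$, and suppose that*
$$\sup_u|g(u)|\le\Delta,\qquad\lambda_1,\ \lambda_1'\le2\sqrt n+\Delta^{2/3}n^{1/6}. \tag{2.3}$$
*Then $\lambda$ is $C\Delta\log n$-stable.*

*Proof.* Take $\gamma=\sqrt n$, $T=\log n$, and $N$ large. The entire function
$$f(z)=\gamma^z\prod_{i\le N}(z-x_i)\Big/\Gamma(z+N+\tfrac12)$$
has zero set $\mathcal L(\lambda)$. By (2.1), moving a particle from $y$ to $x$ multiplies $a_\gamma$ by $|f(x)|/(|x-y|\,|f'(y)|)$. The zeros are real and at least $1$ apart, so the Hadamard product gives
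$$|f(x)|\le|f(x+iT)|,\qquad|f(y+iT)|\le T|f'(y)|\prod_{m\ge1}(1+T^2/m^2)\le e^{\pi T}|f'(y)|.$$
By [IO, Proposition 2.6], $f(z+\frac12)/f(z-\frac12)=\gamma/H(z)$. It remains to show that
$$\pm\sum_m\log|H(m+iT)/\gamma|\le C\Delta\log n. \tag{2.4}$$
Here $m$ runs over the integers between $x$ and $y$, and the sign is plus if $x<y$.

The sum of $(m+iT-u)^{-2}$ over all integers $m$ is $O(e^{-2\pi T})$. Hence its sum over our range is
$$O\big((T+|u-x|)^{-1}+(T+|u-y|)^{-1}+e^{-2\pi T}\big).$$
The function $g$ is supported in $[-3\gamma,3\gamma]$. So (2.2) lets us replace $H(z)/\gamma$ by $\omega(z/\gamma)$ in (2.4), with error $O(\Delta\log n)$. If $x>y$ we are done, because $|\omega|\ge1$.

If $x<y$, every $m$ in the range satisfies $|m|\le2\gamma+\Delta^{2/3}n^{1/6}$. For real $u$ we have $\log|\omega(u)|\le\sqrt{\max(|u|-2,0)}$. Thus $\sum_m\log|\omega(m/\gamma)|\le C\Delta$. Since $|(\log\omega)'(z)|=|z^2-4|^{-1/2}$, the shift by $iT/\gamma$ adds at most $CT$ to this sum. ∎

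## §3. A Gaussian bound for $F_\lambda$

We recall the fermionic formalism of [Ok]; see also [BOO] for the role of the Bessel functions. Identify the Schur functions with the standard orthonormal basis of the charge zero Fock space. The operator $\psi_x$ creates a particle at $x$, and $\psi^*_x$ is its adjoint.

Let $U=\exp\gamma(p_1-\partial/\partial p_1)$. This is a real unitary operator, and
$$U1=\sum_\pi a_\gamma(\pi)s_\pi,\qquad U\psi_yU^{-1}=\sum_xJ_{x-y}\,\psi_x,\qquad U\psi^*_yU^{-1}=\sum_xJ_{x-y}\,\psi^*_x, \tag{3.1}$$
where $\sum_mJ_mz^m=e^{\gamma(z-1/z)}$. For $\gamma\le2\sqrt n$ we have $\Sigma:=\sum_m|J_m|\le C\sqrt n$.

Write $U_{\lambda\pi}=\langle s_\lambda,Us_\pi\rangle$. Expanding $U^{-1}s_\lambda$ in Schur functions gives
$$e^{-\gamma^2/2-\gamma p_1}\,s_\lambda(\gamma+p_1,p_2,\dots)=\sum_\pi U_{\lambda\pi}\,s_\pi(p_1,p_2,\dots). \tag{3.2}$$

**Proposition 3.1.** *If the main diagonal of $\pi$ has $d$ boxes, then*
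$$|U_{\lambda\pi}|\le\Sigma^{2d}\max\{a_\gamma(\tilde\lambda):\operatorname{dist}(\lambda,\tilde\lambda)\le d\}.$$

*Proof.* The vector $s_\pi$ is obtained from $1$ by applying $d$ operators $\psi$ and $d$ operators $\psi^*$. Move $U$ through them by (3.1). Then $Us_\pi$ becomes a combination of such monomials applied to $U1$, and the absolute values of the coefficients sum to at most $\Sigma^{2d}$. The scalar product of each term with $s_\lambda$ is either $0$ or $\pm a_\gamma(\tilde\lambda)$, with $\operatorname{dist}(\lambda,\tilde\lambda)\le d$. ∎

Until the end of §4, the word "stable" means $B$-stable with $\log n\le B\le n^{1/4-\epsilon}$.

**Theorem 3.2 (Gaussian bound).** *Fix $q>1$.*

(i) *If $\lambda\in\mathbb Y_n$ is stable, then $\gamma=\sqrt n+O(B)$ and*
$$|F_\lambda(t)|\le\exp\big(CB^2+\tfrac12\|t\|_q^2\big).$$

(ii) *For every $\lambda\in\mathbb Y_n$,*
$$\dim\lambda\cdot|F_\lambda(t)|\le D_n\exp\big(C\log^2n+\tfrac12\|t\|_q^2\big).$$

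*Proof.* (i) Put $q_1=\sqrt q$. Combine Propositions 2.2 and 3.1 with the inequality $d\le\sqrt{|\pi|}$. This gives
$$\sum_\pi q_1^{-2|\pi|}U_{\lambda\pi}^2\le a_\gamma(\lambda)^2\sum_{m\ge0}q_1^{-2m}\exp\big(C\sqrt m\,(B+\log(m+1))\big)\le a_\gamma(\lambda)^2e^{CB^2}.$$
By the Cauchy–Schwarz inequality and the Cauchy identity, (3.2) is at most
$$a_\gamma(\lambda)\exp\Big(CB^2+\frac12\sum_{j\ge1}q_1^{2j}|p_j|^2/j\Big) \tag{3.3}$$
in absolute value.

Take $p_1=\pm B$ and $p_j=0$ for $j\ge2$. We obtain $n\log(1\pm B/\gamma)\mp\gamma B\le CB^2$, whence $\gamma=\sqrt n+O(B)$. In particular, $\gamma/\sqrt n\le q_1$. Now take $p_1=0$ and apply (1.1).

(ii) Take $\gamma$ and a diagram $\lambda^*$ of maximal dimension from Proposition 2.4. By (i), $\gamma/\sqrt n\le q_1$. Proposition 3.1 now gives $|U_{\lambda\pi}|\le\Sigma^{2d}n^Ca_\gamma(\lambda^*)$ for every $\lambda$. Hence (3.3) holds with $\lambda^*$ in its prefactor and with $B=\log n$. Apply (1.1) again. ∎

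We also need the shape of a stable diagram. We use the following form of the limit shape theorem ([LoS], [VeK1], [VeK2]): if $\lambda_1,\lambda'_1\le3\sqrt n$ and $M_n(\lambda)\ge e^{-o(n)}$, then $\sup|g|=o(\sqrt n)$. Put $h(z)=H(\sqrt n\,z)/\sqrt n$.

**Proposition 3.3.** *Uniformly over stable $\lambda\in\mathbb Y_n$:*

(i) $M_n(\lambda)\ge e^{-CB\sqrt n}$;

(ii) $\lambda_1,\lambda'_1\le(2+o(1))\sqrt n$;

(iii) *for each $q>1$, the function $h$ is holomorphic on $\{|\omega(z)|\ge q\}$, and $h/\omega\to1$ uniformly there.*

*Proof.* (i) Any two diagrams in $\mathbb Y_n$ are at distance at most $2\sqrt n$. Apply Proposition 2.2 to a diagram $\pi$ of maximal dimension, for which $M_n(\pi)\ge e^{-C\sqrt n}$.

(ii) Let $y\in\mathcal L(\lambda)$, so that $a_\gamma(\lambda)=\langle s_\lambda,\psi_y\psi_y^*U1\rangle$. Since $\psi^*_b1=0$ for $b>0$, formula (3.1) gives
$$\psi_y^*U1=\sum_{b<0}J_{y-b}\,U\psi^*_b1=\sum_{b<0}\sum_xJ_{y-b}J_{x-b}\,\psi_x^*U1.$$
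By stability, $|\langle s_\lambda,\psi_y\psi^*_xU1\rangle|\le e^Ba_\gamma(\lambda)$. Therefore
$$1\le e^B\,\Sigma\sum_{m>y}|J_m|.$$
Cauchy's estimate gives $|J_m|\le z^{-m}e^{\gamma(z-1/z)}$ for $z>1$. If $y\ge(2+\delta)\sqrt n$ with $\delta>0$ fixed, the last sum is at most $e^{-c\sqrt n}$. This is impossible. The claim about columns follows by transposition.

(iii) Combine (i), (ii), the limit shape theorem, and (2.2). ∎

## §4. Cumulants and the local form of $F_\lambda$

In this section $\lambda\in\mathbb Y_n$ is stable. Define the cumulants $\kappa$ by the formal expansion
$$\log F_\lambda(t)=\sum_{m\ge1}\frac1{m!}\sum_{j_1,\dots,j_m\ge2}\kappa_{j_1\dots j_m}\,t_{j_1}\cdots t_{j_m}.$$
Thus $\kappa_j=\eta_j$.

In our normalization, the generalized Frobenius formula of [RŚ] reads
$$\eta_{(j_1,\dots,j_m)}=\oint\!\cdots\!\oint\prod_{s<s'}(1+f_{ss'})\prod_{s=1}^m\frac{-\sqrt n\;h_{j_s}(z_s)}{j_s^{3/2}}\,\frac{dz_s}{2\pi i}, \tag{4.1}$$
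where
$$h_j(z)=\prod_{b=0}^{j-1}h\Big(z-\frac b{\sqrt n}\Big),\qquad f_{ss'}=\frac{j_sj_{s'}/n}{(z_s-z_{s'}-j_s/\sqrt n)(z_s-z_{s'}+j_{s'}/\sqrt n)}.$$
The contours are large circles with $|z_1|\ll\dots\ll|z_m|$.

Expand the first product in (4.1) as a sum over graphs on $\{1,\dots,m\}$. Each integral factors over the connected components. Hence $\kappa_{j_1\dots j_m}$ is given by the same formula with the sum restricted to connected graphs.

**Proposition 4.1.** *Fix $q>1$. There is $\delta>0$ such that, for $r=j_1+\dots+j_m\le\delta\sqrt n$,*
$$|\kappa_{j_1\dots j_m}|\le C\,m!\,q^r\sqrt n\,\Big(\frac{C\log n}{\sqrt n}\Big)^{m-1}.$$
*For $m=2$ the logarithm can be omitted.*

*Proof.* Since $q$ is arbitrary, it suffices to prove the bound with $q^{2r}$. Cut $[0,1]$ into consecutive intervals of lengths $j_1/r,\dots,j_m/r$, and let $y_s$ be their midpoints. Let $z_s$ run over the ellipse
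$$|\omega(z)|=q^{1/2}+(q^{3/4}-q^{1/2})\,y_s.$$
Writing $\phi_{ss'}$ for the angle between $\omega(z_s)$ and $\omega(z_{s'})$, we have
$$|z_s-z_{s'}|\ge c\,(|y_s-y_{s'}|+|\phi_{ss'}|),\qquad|y_s-y_{s'}|\ge(j_s+j_{s'})/2r.$$
For small $\delta$ this gives $|z_s-z_{s'}|\ge2(j_s+j_{s'})/\sqrt n$. By Proposition 3.3, the contours can then be moved to these ellipses without crossing a pole. On them,
$$|h_j|\le q^j,\qquad|f_{ss'}|\le\frac{4j_sj_{s'}}{n\,|z_s-z_{s'}|^2}.$$

Comparing sums over $s'$ with integrals over $[0,1]$, we obtain
$$\sum_{s'\ne s}|f_{ss'}|\le\frac{Cr^2}n\le C,$$
$$\sum_{s'\ne s}\,\sup_{z_{s'}}\oint|f_{ss'}|\,|dz_s|\le\sum_{s'\ne s}\frac{Cj_sj_{s'}}{n\,|y_s-y_{s'}|}\le\frac{Cj_s\,r\log n}n.$$

Every connected graph contains a spanning tree. So the sum over connected graphs is bounded by the sum of $\prod|f_{ss'}|$ over trees, multiplied by $\prod(1+|f_{ss'}|)\le C^m$. Root the trees at $1$ and integrate starting from the leaves. Then sum independently over the parent of each vertex. The result is
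$$|\kappa_{j_1\dots j_m}|\le C^mq^rn^{m/2}\,(r\log n/n)^{m-1}.$$
Finally, $r^{m-1}\le C^mm!\,q^r$. For $m=2$ we have $y_2-y_1=\frac12$, so no logarithm appears. ∎

**Proposition 4.2.** *For each $q>1$ we have $|\eta_j|\le CBq^j$ for all $j\ge2$.*

*Proof.* Again it suffices to obtain $q^{2j}$. Let $N=\lfloor\delta\sqrt n\rfloor$. For $j>N$, Theorem 3.2 and Cauchy's estimate give $|\eta_j|\le e^{CB^2}q^j\le q^{2j}$. For $\log^2n<j\le N$, Proposition 4.1 gives $|\eta_j|\le C\sqrt n\,q^j\le q^{2j}$.

Now let $j\le\log^2n$. Let $f(y)$ be the restriction of $F_\lambda$ to the $j$th coordinate axis. Let $L(y)$ be the Taylor polynomial of $\log f$ of degree $\lfloor N/j\rfloor$. By Theorem 3.2 and Proposition 4.1,
$$|f(y)|\le e^{CB^2},\qquad|L(y)-\eta_jy|\le CB^2\qquad\text{for }|y|\le2Bq^{-j}.$$
Put $R=\min(Bq^{-j},\,n^{1/2-\epsilon}/|\eta_j|)$. The function $fe^{-L}-1$ vanishes at $0$ to order greater than $N/j$. On the disc $|y|\le2R$ it is bounded by $\exp(Cn^{1/2-\epsilon})$. By the Schwarz lemma, it is at most $\frac12$ in absolute value on the disc $|y|\le R$.

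Taking $y=\pm R$, we get $|\eta_j|R\le CB^2$. Since $B^2\le n^{1/2-2\epsilon}$, this forces $R=Bq^{-j}$, and the claim follows. ∎

**Proposition 4.3.** *For each $q>1$ there is $\delta>0$ such that*
$$\kappa_{jj'}=-\delta_{jj'}+O\big(q^{j+j'}B/\sqrt n\big)\qquad\text{for }j+j'\le\delta\sqrt n.$$

*Proof.* Consider the free cumulants
$$R_{j+1}=-\frac1j\oint h(z)^j\,\frac{dz}{2\pi i},$$
which are the leading parts of the characters on cycles; compare [IO, §10]. For $j\le\delta\sqrt n$ we have $|h_j-h^j|\le Cj^2q^j/\sqrt n$ on the ellipse $|\omega|=\sqrt q$. Thus (4.1) and Proposition 4.2 give
$$|R_{j+1}|\le CBq^{2j}/\sqrt n,\qquad j\ge2.$$
For $j>\delta\sqrt n$ this bound follows directly from $|h|\le q$.

Lagrange inversion gives
$$z=h+h^{-1}+\sum_{j\ge2}R_{j+1}h^{-j}$$
near infinity. By analytic continuation the identity holds on $\{|\omega|\ge q^3\}$. Since $z=\omega+\omega^{-1}$, we get $h=\omega+O(B/\sqrt n)$ there.

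As $q$ is arbitrary, we may insert this estimate into the integral for $\kappa_{jj'}$. Within the stated error, that integral equals
$$\frac1{\sqrt{jj'}}\oint\!\oint\frac{\omega(z)^j\,\omega(z')^{j'}}{(z-z')^2}\,\frac{dz\,dz'}{(2\pi i)^2}.$$
In the variables $u=\omega(z)$, $v=\omega(z')$, the kernel becomes $\big((u-v)^{-2}-(uv-1)^{-2}\big)\,du\,dv$. The first term contributes $0$, and the second contributes $-\delta_{jj'}$. ∎

Put $\mathcal E=B^3n^{-1/2}\log^2n$. Note that $\mathcal E/B\to0$.

**Theorem 4.4 (Local form of $F_\lambda$).** *Fix $q>1$ and $A>0$. On the ball $\|t\|_q\le AB$,*
$$F_\lambda(t)=\exp\Big(\sum_j\eta_jt_j-\frac12\sum_jt_j^2+R_\lambda(t)\Big).$$
*The function $R_\lambda$ is holomorphic and real at real points, and on this ball*
$$|R_\lambda(t)|\le C\mathcal E,\qquad|R_\lambda(t)-R_\lambda(t')|\le C\,\frac{\mathcal E}B\,\|t-t'\|_q.$$

*Proof.* Apply Propositions 4.1–4.3 with $q_1=q^{1/3}$, and let $N=\lfloor\delta\sqrt n\rfloor$. Give $t_j$ degree $j$, and let $L$ be the part of $\log F_\lambda$ of degree at most $N$.

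If $\|t\|_{q_1^2}\le AB$, then $\sum q_1^j|t_j|\le CB$. The three propositions then give
$$L(t)=\sum_j\eta_jt_j-\frac12\sum_jt_j^2+O(\mathcal E)=O(B^2).$$
Here the terms of degree greater than $N$ in the two sums are $O(B^2q_1^{-N/2})$.

Now let $\|t\|_q\le AB$, and consider
$$\varphi(y)=F_\lambda(y\star t)\,e^{-L(y\star t)},\qquad|y|\le q_1.$$
We have $\varphi(y)=1+O(y^{N+1})$ at the origin, and $|\varphi|\le e^{CB^2}$ by Theorem 3.2. The Schwarz lemma gives
$$|\varphi(1)-1|\le q_1^{-N}e^{CB^2}\le e^{-c\sqrt n}.$$
This proves the formula and the first bound on $R_\lambda$. The second bound follows from Cauchy's estimate on the ball of radius $2AB$. ∎

## §5. The asymptotic formula

**Theorem 5.1 (Asymptotics of the Littlewood–Richardson coefficients).** *Let $\log n\le B\le n^{1/4-\epsilon}$, and let $\lambda,\mu,\nu$ be $B$-stable. Then*
$$c^\lambda_{\mu\nu}=\frac{\dim\lambda\,\dim\mu\,\dim\nu}{k!\,l!}\;\mathcal M\,\exp O\big(B^3n^{-1/2}\log^2n\big),$$
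*where $\mathcal M$ is given by (0.2). Moreover, $|\log\mathcal M|\le CB^2$.*

The results of §§3–4 apply to all three diagrams, with $\epsilon/2$ in place of $\epsilon$. Fix $q>1$ so that $s:=q^2\sigma<1$. By (1.2) and Theorem 3.2,
$$|P_x(t)|,\ |Q(t)|\le\exp\big(CB^2+\tfrac12\|t\|_s^2\big),\qquad|x|\le q. \tag{5.1}$$
The expectation $\mathbb E\exp\|t\|_s^2=\prod_{j\ge2}(1-s^{2j})^{-1}$ is finite. Hence $|I(x)|\le e^{CB^2}$ for $|x|\le q$, and
$$|w_r|\le e^{CB^2}q^{-r}. \tag{5.2}$$

For real $x\in[1/q,q]$ define
$$S(x)=\sum_{j\ge2}\frac{2x^j\eta_j\zeta_j-x^{2j}(\zeta_j^2+\Theta_j\eta_j^2)}{2(1-x^{2j}\Theta_j)},\qquad\mathcal M(x)=e^{S(x)}\prod_{j\ge2}(1-x^{2j}\Theta_j)^{-1/2}.$$
Then $\mathcal M(1)=\mathcal M$. By (1.2) and Proposition 4.2, the functions $S(x)$, $\log\mathcal M(x)$ and $(\log\mathcal M(x))'$ are all $O(B^2)$.

**Proposition 5.2.** *Uniformly in $x\in[1/q,q]$, we have $I(x)=\mathcal M(x)\,e^{O(\mathcal E)}$.*

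*Proof.* Put $\zeta'_j=(x/\sigma)^j\zeta_j$ and $\Theta'_j=(x/\sigma)^{2j}\Theta_j$. By Theorem 4.4, on any ball $\|t\|_s\le AB$,
$$P_x(t)=\exp\Big(\sum\zeta'_jt_j-\tfrac12\sum\Theta'_jt_j^2+R_P(t)\Big),$$
$$Q(t)=\exp\Big(\sum\sigma^j\eta_jt_j-\tfrac12\sum\sigma^{2j}t_j^2+R_Q(t)\Big).$$
The remainders satisfy the bounds of that theorem in the norm $\|\cdot\|_s$.

*Step 1: Shift to the saddle point.* Define real sequences $a,b$ by
$$a_j+\sigma^{2j}b_j=\sigma^j\eta_j,\qquad b_j+\Theta'_ja_j=\zeta'_j.$$
Proposition 4.2, applied with $\sqrt q$, gives $|a_j|,|b_j|\le CB(q^{3/2}\sigma)^j$. Thus $\|a\|_{1/s},\|b\|_{1/s}\le CB$.

For any polynomials $P,Q$,
$$\mathbb E[P(t)Q(\bar t)]=\mathbb E\big[P(t+a)\,Q(\bar t+b)\,e^{-b\cdot t-a\cdot\bar t-a\cdot b}\big].$$
This is checked directly on exponential generating functions. Let $G(t)$ be the integrand on the right for $P=P_x$.

*Step 2: The outer region.* By (5.1),
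$$|G(t)|\le\exp\big(CB^2+CB\|t\|_s+\|t\|_s^2\big).$$
For some $c>0$, the expectation of $\exp((1+c)\|t\|_s^2)$ is still finite. So we can choose $A$ such that the region $\|t\|_s>AB$ contributes at most $e^{S(x)-2B^2}$.

*Step 3: The inner region.* For $\|t\|_s\le AB$, the linear terms cancel by the choice of $a$ and $b$. We obtain
$$G(t)=e^{S(x)+R_P(a)+R_Q(b)}\,G_0(t)\,\exp O\Big(\frac{\mathcal E}B\|t\|_s\Big),$$
where
$$G_0(t)=\exp\Big(-\tfrac12\sum\Theta'_jt_j^2-\tfrac12\sum\sigma^{2j}\bar t_j^{\,2}\Big).$$
The number $R_P(a)+R_Q(b)$ is real and is $O(\mathcal E)$. Further,
$$|G_0(t)|\le e^{\|t\|_s^2},\qquad\mathbb E\,G_0=\prod_j(1-x^{2j}\Theta_j)^{-1/2}\ge1.$$
We may drop the last factor of $G$, and then extend the integral of $G_0$ to the whole space. These two changes and the outer region together give a relative error $O(\mathcal E/B+e^{-B^2})=o(1)$. This error is also $O(\mathcal E)$. ∎

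*Proof of Theorem 5.1.* Let $X$ have the gamma distribution with parameter $n+1$, and put $x=n/X$. Write $\mathbf E$ for expectation over $X$. Then
$$\mathbf E\,x^r=n^r/n^{\downarrow r}\le e^{r^2/n},\qquad r\le n/2. \tag{5.3}$$
The event $\mathcal G=\{|X-n|\le n^{3/4}\}$ fails with probability at most $e^{-c\sqrt n}$. We claim that
$$W=\mathbf E[I(x);\mathcal G]+O(e^{-c\sqrt n}). \tag{5.4}$$

There are three errors to bound.

- The terms of (1.3) with $r>r_0$ sum to $O(e^{-cn^{4/5}})$. This follows from (0.1) and Propositions 1.3 and 3.3(i).
- On $\mathcal G$, the terms of $I(x)$ with $r>r_0$ are equally small, by (5.2).
- By (5.2), (5.3) and the Cauchy–Schwarz inequality,
$$\sum_{r\le r_0}|w_r|\,\mathbf E[x^r;\mathcal G^c]\le e^{CB^2-c\sqrt n}\sum_{r\le r_0}q^{-r}e^{2r^2/n}=O(e^{-c\sqrt n}).$$

This proves (5.4).

On $\mathcal G$, Proposition 5.2 gives
$$I(x)=\mathcal M\exp O\big(\mathcal E+B^2|X-n|/n\big).$$
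Since $B^2\le\sqrt n$, we have
$$\mathbf E\big[\exp(\pm CB^2|X-n|/n);\mathcal G\big]=1+O(B^2/\sqrt n).$$
Finally, $\mathcal M\ge e^{-CB^2}$, so the additive error in (5.4) is negligible. ∎

**Corollary 5.3.** *Let $1\le\Delta\le n^{1/4-\epsilon}$. Suppose that each of $\lambda,\mu,\nu$ satisfies (2.3), with its own size in place of $n$. Then $c^\lambda_{\mu\nu}>0$ and $|\log W|\le C\Delta^2\log^2n$. If $\Delta\le n^{1/6-\epsilon}$, then $W/\mathcal M\to1$ uniformly.*

*Proof.* By Proposition 2.5, Theorem 5.1 applies with $B=C\Delta\log n$ and $\epsilon/2$ in place of $\epsilon$. ∎

## §6. Random triples and the largest coefficient

**Theorem 6.1 (Random triples).** *Let $\lambda,\mu,\nu$ be independent, with laws $M_n,M_k,M_l$.*

(i) *The probability that $c^\lambda_{\mu\nu}=0$ is at most $\exp(-n^{1/4-\epsilon})$.*

(ii) *Suppose that $k/n$ converges. Then $W$ converges in distribution to the product (0.2), taken at the limiting $\theta$, in which all $\eta_j(\lambda),\eta_j(\mu),\eta_j(\nu)$ are replaced by independent standard Gaussians. The limit is almost surely positive and finite.*

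*Proof.* For (i), apply Proposition 2.3 and Theorem 5.1 with $B=n^{1/4-\epsilon}$.

The same two results with $B=\log n$ show that $W/\mathcal M\to1$ in probability. By Kerov's theorem [IO, Theorem 6.1], any fixed finite set of the coordinates converges to independent standard Gaussians. Column orthogonality gives $\langle\eta_j^2\rangle_{M_n}=n^{\downarrow j}/n^j\le1$. So, by (1.2), the logarithm of the $j$th factor of (0.2) has mean absolute value $O(\sigma^{2j})$. This holds uniformly in $n$, and also in the limit. Claim (ii) follows. ∎

**Theorem 6.2 (The largest coefficient).** *Uniformly for $k/n\in[\theta_0,1-\theta_0]$,*
$$\mathbf c(n,k)=\frac{D_nD_kD_l}{k!\,l!}\,e^{O(\log^2n)}.$$
*The same estimate holds for $c^\lambda_{\mu\nu}$ whenever $\lambda,\mu,\nu$ have maximal dimensions. With $m=\lfloor n/2\rfloor$,*
$$\mathbf c(n)=\frac{D_nD_m^2}{(m!)^2}\,e^{O(\log^2n)}=2^{n/2}e^{-\Theta(\sqrt n)}.$$

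*Proof.* Diagrams of maximal dimension are $C\log n$-stable by Proposition 2.4. For three such diagrams, Theorem 5.1 gives $|\log W|\le C\log^2n$. This proves the second claim and the lower bound in the first.

For an arbitrary triple, repeat the derivation of (5.2) using part (ii) of Theorem 3.2. We get
$$\dim\lambda\,\dim\mu\,\dim\nu\cdot|w_r|\le D_nD_kD_l\,e^{C\log^2n}q^{-r}.$$
By (5.3), the terms of (1.3) with $r\le r_0$ satisfy the required upper bound. The other terms are negligible by Proposition 1.3, because $D_j^2\ge j!\,e^{-C\sqrt j}$.

We turn to $\mathbf c(n)$. Counting dimensions in induction and restriction gives
$$c^\lambda_{\mu\nu}\dim\lambda\le\binom nk\dim\mu\,\dim\nu,\qquad c^\lambda_{\mu\nu}\dim\mu\,\dim\nu\le\dim\lambda.$$
Hence $\mathbf c(n,k)\le\binom nk^{1/2}$, and only $k\in[n/3,2n/3]$ matters.

Apply Proposition 2.4 at size $m$ to diagrams $\pi$ of sizes $k$ and $l$. This gives
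$$\frac{D_kD_l}{k!\,l!}\le n^C\Big(\frac{D_m}{m!}\Big)^2.$$
For $k=m$ the reverse inequality holds up to a factor $n$, since $D_{m+1}\ge D_m$. This proves the first expression for $\mathbf c(n)$. The second follows from the theorem of Vershik and Kerov [VeK2] that $D_n=\sqrt{n!}\,e^{-\Theta(\sqrt n)}$. ∎

## §7. Discussion

In the representation induced from $\mu\otimes\nu$, the isotypic component of type $\lambda$ has relative dimension $M_n(\lambda)W$. The $j$th factor of (0.2) is the density of a Gaussian law with mean $\zeta_j$ and variance $1-\Theta_j$, taken with respect to the standard Gaussian law. So Theorem 5.1 is a local limit theorem for outer products that holds at each individual stable diagram. When $\mathcal E\to0$, the microscopic details of the three diagrams enter the asymptotics only through their dimensions.

Some condition on first rows and columns is necessary in Corollary 5.3. Lengthening one row changes the profile by at most $2$, whereas $\mu_1>\lambda_1$ forces $c^\lambda_{\mu\nu}=0$.

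Our method stops at $B\approx n^{1/4}$. The relevant degrees are of order $B^2$, and Proposition 4.1 controls them only up to order $\sqrt n$. We obtain no formula for triples at a macroscopic distance from the limit shape.

Theorem 6.2 reduces the problem of the largest coefficient to that of the largest dimension, and does not itself evaluate $D_n$. For example, a relation $\log(D_n/\sqrt{n!})\sim-d\sqrt n$ gives
$$\log\big(2^{-n/2}\,\mathbf c(n)\big)\sim-(1+\sqrt2)\,d\,\sqrt n.$$
We do not know whether the factor $e^{O(\log^2n)}$ can be replaced by a bounded one.
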